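\documentclass[3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\real}{\mathbb{R}}
\newcommand{\cmplx}{\mathbb{C}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\num}{\mathbb{N}}
\newcommand{\Part}{\mathcal{P}}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{rk*}{Remark}

\begin{document}
\begin{frontmatter}

\title{Koopman operators on $L^p$, $p\neq 2$, determine the dynamics up to finite extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the $L^2$ space of the invariant measure, the Koopman operator of a deterministic chaotic system can be unitarily equivalent to that of pure noise. We show that this loss of information is special to the exponent 2. Let $1\leq p<\infty$, $p\neq 2$. If the Koopman operators of two ergodic systems on $L^p$ are similar, through any bounded invertible linear map, then each system is a factor of a finite extension of the other. More generally, an intertwining embedding of distortion $D$ yields an extension with at most $D^{2p/|p-2|}$ points in each fiber. This exponent is optimal, and the finite extensions cannot be omitted. It follows that Kolmogorov--Sinai entropy is a similarity invariant of the Koopman operator on $L^p$, and that this operator determines a Bernoulli system of finite entropy up to isomorphism. Topological entropy is likewise a similarity invariant on the space of continuous observables. In contrast, essentially every system has an invariant reproducing kernel Hilbert space on which its Koopman operator is one fixed weighted shift. We also prove that for a system of positive entropy the time delays of finitely many observables never span a dense subspace of $L^1$, which answers a question of Thouvenot.
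\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sect:intro}

Operator-theoretic methods for time series replace an unknown nonlinear system by a linear object, its Koopman operator \cite{Koopman}, and then try to read properties of the system from that object. Eigenvalues, spectra and multiplicities are all unchanged by a bounded, invertible, linear change of variables in the space of observables. A basic question for the whole approach is therefore how much of a dynamical system is determined by its Koopman operator up to similarity. We study this question for measure-preserving, ergodic dynamics.

On $L^2$ the situation is classical. There, similarity of Koopman operators is the same as unitary equivalence, and a system with pure point spectrum is determined by its eigenvalues \cite{vN,HvN}. For chaotic systems almost nothing is determined. All Bernoulli systems have unitarily equivalent Koopman operators, and Kolmogorov \cite{Kolmogorov} had to introduce a non-spectral invariant, the entropy, to tell them apart.

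Many techniques are now available for extracting Koopman spectra from data, among them harmonic averaging \cite{MB}, dictionary methods \cite{WKR}, moment methods \cite{KPM}, and algorithms with error control \cite{CMS}. Others change the space of observables, usually to a reproducing kernel Hilbert space (RKHS) \cite{Kawahara,BCC}. Our starting point is the work of Das and Giannakis \cite{DG}, who use RKHS norms to separate Koopman eigenfunctions from a continuous spectrum that resembles noise. They point out that the Koopman operator also acts on the spaces $L^p$ and $C^0$, and that the existence of invariant RKHSs is not clear. This leads one to ask whether some natural space of observables retains the chaotic part of the dynamics. Finite-dimensional Koopman models do not \cite{Finite}.

The known positive results either assume more than linear equivalence or give only qualitative information. An intertwining map that preserves products of observables comes from an isomorphism of the systems \cite{EFHN}. So does an intertwining surjective isometry of $L^p$ for $p\neq2$, up to a multiplier \cite{Lamperti}, and near-isometries of $L^p$ are close to isometries \cite{Alspach}. On the other hand, injective Markov intertwiners with dense range need not come from factor maps \cite{FL}. As for entropy, Iwanik \cite{Iwanik} proved that its positivity forces infinite multiplicity on $L^p$ for $p>1$. Work of Glasner and Weiss \cite{GW} and Kerr and Li \cite{KerrLi} detects the positivity of topological entropy through $\ell^1$ sequences in orbits of continuous observables. To our knowledge, it was not known whether the value of the entropy is preserved by similarity on $L^p$.

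In this paper we prove that, for $p\neq2$, any intertwining embedding between $L^p$ spaces produces an equivariant, finite-valued map between the state spaces. No positivity, multiplicativity or closeness to an isometry is assumed. The proof borrows two ideas from Banach space theory: the representation of operators by random measures with an atomic part \cite{Kalton,ES}, and the use of limits of square functions \cite[Section~9]{JMST}. Such limits depend on arbitrary choices and need not respect the dynamics. The new step is to collect them into a convex set on which the atomic mass stays bounded above and below. A strictly convex or concave variational problem then selects an invariant element.

Section~\ref{sect:examples} illustrates the results with a toral automorphism and with white noise, and gives examples which show that our conclusions are sharp.

\section{Assumptions and statement of the main results}\label{sect:results}

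We compare two systems with the same group of times $\Gamma$. The main cases are $\Gamma=\integer$ and $\Gamma=\real$.

\begin{Assumption}\label{A1}
$\Gamma$ is a countable group or $\real$. The maps $\Phi^t$ and $\Psi^t$, $t\in\Gamma$, form measurable, measure-preserving, ergodic actions on standard probability spaces $(X,\mu)$ and $(Y,\nu)$, respectively.
\end{Assumption}

\paragraph{The Koopman operators} Put $U^tf=f\circ\Phi^t$ and $V^tg=g\circ\Psi^t$. These are invertible isometries of the complex spaces $L^p(\mu)$ and $L^p(\nu)$. We call $U$ and $V$ \emph{similar on $L^p$} if there is a bounded, invertible, linear $A:L^p(\mu)\to L^p(\nu)$ with $AU^t=V^tA$ for all $t$. When $\Gamma=\integer$ we write $\Phi=\Phi^1$ and $U=U^1$, and $h(\Phi)$ denotes the Kolmogorov--Sinai entropy.

\paragraph{Spectral decomposition} For $\Gamma=\integer$, the orthogonal projection onto the closed span $\mathcal D\subseteq L^2(\mu)$ of the eigenfunctions is the conditional expectation onto the Kronecker factor, so it acts on every $L^p(\mu)$. We denote its kernel there by $\mathcal D_p^\perp$. This is the continuous-spectrum subspace, which plays the role of noise in \cite{DG}. To include it in our results, we allow the intertwiner to be defined only on the kernel of a conditional expectation. The reader may take $Q=0$ on a first reading.

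\begin{Assumption}\label{A2}
We have $1\leq p<\infty$ and $p\neq2$. The operator $Q$ on $L^p(\mu)$ is either zero, or the conditional expectation onto a $\Phi$-invariant $\sigma$-algebra whose conditional measures are almost surely non-atomic. The linear map $A:\ker Q\to L^p(\nu)$ satisfies $AU^t=V^tA$ for all $t\in\Gamma$, and
\begin{equation}\label{eq:D}
\|f\|_p\leq\|Af\|_p\leq D\|f\|_p,\quad\forall f\in\ker Q.
\end{equation}
\end{Assumption}

Every operator that is bounded above and below satisfies \eqref{eq:D} after rescaling. We call $D$ its distortion.

\paragraph{Virtual factors} A \emph{joining} is a probability measure on $X\times Y$ that has marginals $\mu$ and $\nu$ and is invariant under all $\Phi^t\times\Psi^t$. We say that $\Phi$ is a \emph{virtual factor of $\Psi$ of degree at most $k$} if some ergodic joining is carried by a Borel set with at most $k$ points over each $y\in Y$. In that case $\Phi$ is a factor of an ergodic extension of $\Psi$ whose fibers have at most $k$ points. Informally, the state $y$ determines the state $x$ up to $k$ possibilities. For $k=1$ this says that $\Phi$ is a factor of $\Psi$. Our main result is the following.

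\begin{theorem}\label{thm:main}
Under Assumptions~\ref{A1} and~\ref{A2}, $\Phi$ is a virtual factor of $\Psi$ of degree at most $D^{2p/|p-2|}$. In particular:
\begin{enumerate}[(i)]
\item If $D<2^{|1/2-1/p|}$, then $\Phi$ is a factor of $\Psi$.
\item If $U$ and $V$ are similar on $L^p$, then each system is a virtual factor of the other.
\end{enumerate}
\end{theorem}

The exponent $2p/|p-2|$ cannot be lowered, and similarity does not imply isomorphism, even for real-analytic mixing flows. Both facts are shown in Section~\ref{sect:examples}. For many chaotic and mixed-spectrum systems, however, the finite ambiguity disappears.

\begin{cor}\label{cor:entropy}
Let Assumption~\ref{A1} hold with $\Gamma=\integer$, and let $1\leq p<\infty$, $p\neq2$.
\begin{enumerate}[(i)]
\item If $U$ and $V$ are similar on $L^p$, then $h(\Phi)=h(\Psi)$. If both entropies are positive, it is enough that the restrictions of $U$ and $V$ to their subspaces $\mathcal D^\perp_p$ be similar.
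\item Let $\Phi$ be a Bernoulli shift of finite entropy. Then $U$ is similar to the restriction of $V$ to a closed invariant subspace of $L^p(\nu)$ iff $h(\Phi)\leq h(\Psi)$.
\item Let $\Psi$ be a Bernoulli shift of finite entropy. Then $U$ and $V$ are similar on $L^p$ iff $\Phi$ and $\Psi$ are isomorphic.
\item The same equivalence holds if each of $\Phi$ and $\Psi$ is the product of a Bernoulli shift and a system with pure point spectrum.
\end{enumerate}
\end{cor}

\begin{rk*}
Claim~(ii) characterizes entropy in purely linear terms. Claim~(iii), in which $\Phi$ is an arbitrary ergodic system, is a counterpart for Bernoulli systems of the Halmos--von Neumann theorem. For SRB measures of $C^2$ diffeomorphisms, the entropy is the sum of the positive Lyapunov exponents \cite{LY}, so that sum is also a similarity invariant.
\end{rk*}

We derive Theorem~\ref{thm:main} from a general result on embeddings of $L^p$ spaces, which does not use ergodicity. Call a Borel function $w:X\times Y\to[0,\infty)$ a \emph{weight} if $\{x:w(x,y)>0\}$ is countable for every $y$. By the Lusin--Novikov theorem \cite[Theorem~18.10]{Kechris}, sums and suprema of a weight over $x$ are Borel functions of $y$.

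\begin{theorem}\label{thm:weight}
Let a countable group $\Gamma$ act by measure-preserving maps $\Phi^t$ and $\Psi^t$ on standard probability spaces $(X,\mu)$ and $(Y,\nu)$. Let Assumption~\ref{A2} hold, and put $q=p/2$. Then there is a weight $w$ with the following properties.
\begin{enumerate}[(i)]
\item For $\nu$-a.e.\ $y$, we have $w(\Phi^tx,\Psi^ty)=w(x,y)$ for all $x\in X$ and $t\in\Gamma$.
\item For every Borel set $E\subseteq X$,
\[ \mu(E)\leq\int_Y\sum_{x\in E}w(x,y)^q\,d\nu(y)\leq D^p\mu(E). \]
\item The integral $\int_Y\big(\sum_xw(x,y)\big)^q\,d\nu(y)$ is at most $D^p$ if $q>1$, and at least $1$ if $q<1$.
\end{enumerate}
\end{theorem}

\paragraph{Continuous observables} A similar rigidity holds on $C^0$, where no invariant measure is singled out.

\begin{theorem}\label{thm:C0}
Let $\Phi$ and $\Psi$ be homeomorphisms of compact metric spaces $X$ and $Y$. Let $A:C^0(X)\to C^0(Y)$ be bounded and invertible, with $AU=VA$. Then for every ergodic measure $\mu$ of $\Phi$ there is an ergodic measure $\nu$ of $\Psi$ such that $(\Phi,\mu)$ is a virtual factor of $(\Psi,\nu)$ of degree at most $\|A\|\|A^{-1}\|$. In particular, $\Phi$ and $\Psi$ have the same topological entropy.
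\end{theorem}

\paragraph{Reproducing kernel Hilbert spaces} An RKHS with a continuous kernel lies inside $C^0(X)$, so one might expect it to share this rigidity. It need not. Let $\mathcal G$ be the Hilbert space of complex arrays $c=(c_{n,j})_{n\in\integer,\,j\in\num}$ with
\[ \|c\|^2=\sum_{n,j}4^{|n|+j}|c_{n,j}|^2<\infty, \]
and let $W$ be the bounded invertible shift $(Wc)_{n,j}=c_{n-1,j}$.

\begin{theorem}\label{thm:RKHS}
Let $X$ be a compact metric space without isolated points, and $\Phi$ a homeomorphism of $X$ with a non-periodic point. Then there is a continuous, strictly positive-definite kernel on $X$ whose RKHS $\mathcal H$ is dense in $C^0(X)$ and invariant under $U^{\pm1}$, and such that $U|\mathcal H$ is unitarily equivalent to $W$.
\end{theorem}

Thus invariant RKHSs satisfying the kernel assumptions of \cite{DG} always exist for the sampled dynamics considered there. Unless the kernel is further restricted, however, the Koopman operator on such a space need not distinguish an irrational rotation from a chaotic map.

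\paragraph{Relation to delay-coordinate methods} Harmonic averaging and moment methods use linear combinations of time delays of finitely many observables, while kernel methods use infinitely many observables. Thouvenot asked whether, for every ergodic system, the delays of a single observable can span a dense subspace of $L^1$; see \cite{Iwanik,KL}. Iwanik's theorem excludes this on $L^p$, $p>1$, for systems of positive entropy, but leaves $p=1$ open. Our last result settles that case.

\begin{theorem}\label{thm:cyclic}
Let $\Phi$ be an invertible ergodic transformation of $(X,\mu)$ with $h(\Phi)>0$. Then for any $f_1,\ldots,f_r\in L^1(\mu)$, the span of $\{U^nf_j:n\in\integer,\ 1\leq j\leq r\}$ is not dense in $L^1(\mu)$.
\end{theorem}

\paragraph{Outline of the paper} Section~\ref{sect:main} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:entropy} from Theorem~\ref{thm:weight}. Section~\ref{sect:Lp} collects the facts about $L^p$ spaces that are used in Section~\ref{sect:weight} to prove Theorem~\ref{thm:weight}. Theorems~\ref{thm:C0} and~\ref{thm:RKHS} are proved in Section~\ref{sect:cont}, and Theorem~\ref{thm:cyclic} in Section~\ref{sect:cyclic}. Examples follow in Section~\ref{sect:examples}.

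\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

We may assume that $\Gamma$ is countable. Indeed, the Koopman group of a measurable flow is strongly continuous on $L^2$. Hence the restriction of an ergodic flow to rational times is ergodic. Moreover, a joining $\lambda$ for the rational times is a joining of the flows, because $t\mapsto\int U^tf(x)\,V^tg(y)\,d\lambda$ is continuous for all $f\in L^2(\mu)$ and $g\in L^2(\nu)$.

Let $w$ be the weight given by Theorem~\ref{thm:weight}, and put
\[ s(y)=\sum_xw(x,y),\qquad \sigma(y)=\sum_xw(x,y)^q,\qquad a(y)=\sup_xw(x,y). \]
These functions are $\Psi$-invariant, so they are a.e.\ equal to constants $s$, $\sigma$ and $a$. By Theorem~\ref{thm:weight}(ii), $1\leq\sigma\leq D^p$. Therefore $a>0$, and for a.e.\ $y$ the supremum is attained at a finite, nonzero number of points. This number is again an invariant function, hence a constant $k$.

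Suppose that $q>1$. Then $ka\leq s$ and $s^q\leq D^p$, so that
\[ 1\leq\sigma\leq a^{q-1}s\leq k^{1-q}s^q\leq k^{1-q}D^p. \]
Suppose that $q<1$. Then $ka^q\leq\sigma$ and $1\leq s\leq a^{1-q}\sigma$, so that
\[ 1\leq s^q\leq(a^q)^{1-q}\sigma^q\leq k^{q-1}\sigma\leq k^{q-1}D^p. \]
In both cases $k\leq D^{p/|q-1|}=D^{2p/|p-2|}$.

After discarding an invariant null set of $Y$, the Borel set $Z=\{(x,y):w(x,y)=a\}$ is invariant and has exactly $k$ points over each $y$. Hence
\[ \lambda=\int_Y\frac1k\sum_{x:(x,y)\in Z}\delta_{(x,y)}\,d\nu(y) \]
is an invariant probability measure with second marginal $\nu$. By Theorem~\ref{thm:weight}(ii),
\[ \lambda(E\times Y)\leq\frac{1}{ka^q}\int_Y\sum_{x\in E}w(x,y)^q\,d\nu(y)\leq\frac{D^p}{ka^q}\,\mu(E). \]
The first marginal is thus invariant and absolutely continuous with respect to the ergodic measure $\mu$, so it equals $\mu$. Since $\mu$ and $\nu$ are ergodic, almost every ergodic component of $\lambda$ is a joining carried by $Z$. This proves the main assertion. In Claim~(i) the bound forces $k=1$. Claim~(ii) follows by applying the assertion to multiples of $A$ and $A^{-1}$. \qed

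\paragraph{Proof of Corollary~\ref{cor:entropy}} We use the following standard facts \cite{Glasner,Ornstein}.
\begin{enumerate}[(a)]
\item The conditional measures of an ergodic system over a factor are either a.s.\ non-atomic, or a.s.\ uniform on a fixed finite number of points. In the second case the system and the factor have the same entropy.
\item An ergodic system has as a factor every finite-entropy Bernoulli shift of no larger entropy (Sinai).
\item Factors and roots of Bernoulli shifts are Bernoulli, and Bernoulli shifts of equal entropy are isomorphic (Ornstein).
\end{enumerate}
We also use Rudolph's theorem \cite{Rudolph}: a finite extension of a Bernoulli shift is Bernoulli if all of its powers are ergodic.

By (a), a virtual factor of $\Psi$ has entropy at most $h(\Psi)$. Also by (a), a system of positive entropy has non-atomic conditional measures over its Kronecker factor, so that $\mathcal D_p^\perp$ is of the form $\ker Q$ allowed in Assumption~\ref{A2}. Theorem~\ref{thm:main} now gives Claim~(i) and the ``only if'' part of Claim~(ii). The ``if'' part follows from (b).

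In Claims~(iii) and~(iv), isomorphism clearly implies similarity. Suppose that $U$ and $V$ are similar on $L^p$. Eigenfunctions of ergodic systems have constant modulus, so $U$ and $V$ have the same eigenvalues on $L^2$. In Claim~(iv), the pure point factors therefore have the same eigenvalues and are isomorphic \cite{HvN}. The Bernoulli factors are isomorphic by Claim~(i) and (c).

In Claim~(iii), $\Phi$ has no eigenvalue other than 1, so all powers of $\Phi$ and $\Psi$ are ergodic. Consider all $l\geq1$ and all ergodic joinings of $\Phi^l$ and $\Psi^l$ with finite fibers over $Y$. Such joinings exist by Theorem~\ref{thm:main}. Choose one, $\lambda$, with the fewest points per fiber.

If some power of $\Phi^l\times\Psi^l$ were not ergodic for $\lambda$, then $\lambda$ would be the average of finitely many, and at least two, mutually singular ergodic measures for that power. Each would be a joining with fewer points per fiber, which is impossible. By Rudolph's theorem, $(\Phi^l\times\Psi^l,\lambda)$ is Bernoulli. By (c), so are $\Phi^l$ and $\Phi$. Since $h(\Phi)=h(\Psi)$, the two systems are isomorphic. \qed

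\section{Results from the theory of $L^p$ spaces}\label{sect:Lp}

Throughout this section, $q>0$ and $q\neq1$.

\paragraph{Square functions} The first lemma is the classical Gaussian argument of Marcinkiewicz and Zygmund.

\begin{lemma}\label{lem:MZ}
If $A$ satisfies \eqref{eq:D}, then for every finite family $(f_i)$ in its domain,
\[ \Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p\leq\Big\|\Big(\sum_i|Af_i|^2\Big)^{1/2}\Big\|_p\leq D\,\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p. \]
\end{lemma}

\begin{proof}
For independent standard complex Gaussian variables $\xi_i$ and any $z_i\in\cmplx$, we have $\mathbb E|\sum_i\xi_iz_i|^p=\mathbb E|\xi_1|^p\,(\sum_i|z_i|^2)^{p/2}$. Apply \eqref{eq:D} to $\sum_i\xi_if_i$, raise to the power $p$, and take expectations.
\end{proof}

\paragraph{Limits of convex combinations} We use the following compactness principle of Koml\'os type.

\begin{lemma}[{\cite[Lemma~A1.1]{DS}}]\label{lem:Komlos}
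Let $g_1,g_2,\ldots$ be non-negative measurable functions on a probability space. There are finite convex combinations $\tilde g_n$ of $g_n,g_{n+1},\ldots$ that converge almost everywhere to a function with values in $[0,\infty]$.
\end{lemma}

Lower bounds on integrals are usually lost under convergence in measure. On convex sets they survive, provided that $q\neq1$.

\begin{lemma}\label{lem:closure}
Let $C$ be a convex set of non-negative functions on $(Y,\nu)$ such that $\alpha\leq\int g^q\,d\nu\leq\beta<\infty$ for all $g\in C$. Then the same bounds hold for every limit in measure of elements of $C$.
\end{lemma}

\begin{proof}
Let $q>1$. A sequence that is bounded in $L^q$ and converges in measure also converges weakly in $L^q$. By Mazur's theorem, its limit lies in the norm closure of $C$, where the bounds hold.

Let $q<1$. By Vitali's theorem it suffices to show that $\{g^q:g\in C\}$ is uniformly integrable. If it is not, there is an $\epsilon>0$ for which we can successively choose $g_i\in C$ and sets $B_i'$ such that
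\[ \int_{B'_i}g_i^q\,d\nu\geq\epsilon,\qquad\int_{B_i'}g_l^q\,d\nu\leq2^{-i}\epsilon\quad\text{for }1\leq l<i. \]
The sets $B_l=B_l'\setminus\bigcup_{i>l}B_i'$ are disjoint, and $\int_{B_l}g_l^q\,d\nu\geq\epsilon/2$. Then $g=(g_1+\cdots+g_n)/n$ belongs to $C$ and satisfies $\int g^q\,d\nu\geq n^{1-q}\epsilon/2$. This exceeds $\beta$ for large $n$, a contradiction.
\end{proof}

\paragraph{Atoms} The next lemma also fails at $q=1$.

\begin{lemma}\label{lem:atoms}
Let $\Part_1,\Part_2,\ldots$ be successively finer finite Borel partitions of $X$ that separate points. Let $E$ be a union of cells of one of them, and $\tau$ a finite positive measure. For large $n$, put $S_n=\sum_{P\in\Part_n,\,P\subseteq E}\tau(P)^q$.
\begin{enumerate}[(i)]
\item If $q>1$, then $S_n$ decreases to $\sum_{x\in E}\tau(\{x\})^q$.
\item If $q<1$, then $S_n$ increases to the same sum when $\tau|E$ is purely atomic, and to $\infty$ otherwise.
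\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Part_n(x)$ be the cell containing $x$. Then $S_n=\int_E\tau(\Part_n(x))^{q-1}\,d\tau(x)$, and $\tau(\Part_n(x))$ decreases to $\tau(\{x\})$. Both claims follow by monotone convergence, with $0^{q-1}=\infty$ when $q<1$.
\end{proof}

\paragraph{Strict convexity and concavity} Finally, there is a constant $c_q>0$ such that
\begin{equation}\label{eq:convex}
c_q\big(a^{q/2}-b^{q/2}\big)^2\leq\operatorname{sgn}(q-1)\left[\frac{a^q+b^q}{2}-\Big(\frac{a+b}{2}\Big)^q\right],\quad\forall a,b\geq0.
\end{equation}
By homogeneity it suffices to take $a=1+u$ and $b=1-u$ with $|u|\leq1$. The right-hand side is then continuous, positive for $u\neq0$, and asymptotic to $q|q-1|u^2/2$ as $u\to0$. The square on the left is $O(u^2)$, and \eqref{eq:convex} follows.

\section{Proof of Theorem \ref{thm:weight}}\label{sect:weight}

Choose a countable, $\Gamma$-invariant algebra $\mathcal A$ of Borel subsets of $X$ that separates points. Then $X$ is an invariant Borel subset of the Stone space of $\mathcal A$. It suffices to prove the theorem on that larger space, because by Claim~(ii) the resulting weight vanishes outside $X$ for a.e.\ $y$. We may therefore assume that $X$ is compact, metrizable and totally disconnected, that each $\Phi^t$ is a homeomorphism, and that $\mathcal A$ is the algebra of clopen sets.

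All partitions below are finite and clopen. Fix successively finer partitions $\Part_n$ such that every partition is refined by some $\Part_n$.

\paragraph{Step 1: square functions of partitions} For a partition $\Part$, define a function on $\mathcal A\times Y$ by
\[ m^{\Part}(E,y)=\sum_{P\in\Part,\;P\subseteq E}\big|A(1_P-Q1_P)(y)\big|^2. \]
Let $C_n$ be the convex hull of the functions $m^{\Part}$ with $\Part$ finer than $\Part_n$. These sets decrease with $n$. Put
\[ \epsilon_n=\Big\|\Big(\sum_{P\in\Part_n}(Q1_P)^2\Big)^{1/2}\Big\|_p. \]
Then $\epsilon_n\to0$. This is trivial if $Q=0$. Otherwise it follows from dominated convergence and Lemma~\ref{lem:atoms}(i), applied with exponent 2 to the non-atomic conditional measures.

Let $E$ be a union of cells of $\Part_n$, and let $m=\sum_j\theta_jm^{\Part^{(j)}}$ be an element of $C_n$. Consider the functions $f_{j,P}=\theta_j^{1/2}1_P$, where $P\in\Part^{(j)}$ and $P\subseteq E$. They satisfy
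\[ \sum_{j,P}|f_{j,P}|^2=1_E,\qquad\sum_{j,P}|Qf_{j,P}|^2\leq\sum_{P\in\Part_n}(Q1_P)^2, \]
the second relation because $Q$ is positive and each $\Part^{(j)}$ refines $\Part_n$. Apply Lemma~\ref{lem:MZ} to the family $f_{j,P}-Qf_{j,P}$, and use the triangle inequality in $L^p(\mu;\ell^2)$. Since $q=p/2$, we obtain
\begin{equation}\label{eq:Cn}
\mu(E)^{1/p}-\epsilon_n\leq\Big(\int_Ym(E,y)^q\,d\nu(y)\Big)^{1/p}\leq D\big(\mu(E)^{1/p}+\epsilon_n\big),\quad\forall m\in C_n.
\end{equation}

\paragraph{Step 2: a convex set of limits} Give the measurable functions on $\mathcal A\times Y$ the topology of convergence in $\nu$-measure for each $E\in\mathcal A$. This is a metrizable vector topology, so
\[ \mathcal K=\bigcap_{n}\overline{C_n} \]
is convex. Apply Lemma~\ref{lem:Komlos} to the sequence $m^{\Part_n}$ on $\mathcal A\times Y$, where $\mathcal A$ carries any probability measure of full support. This gives $\tilde m_n\in C_n$ that converge almost everywhere. The limit is finite by \eqref{eq:Cn} and Fatou's lemma, and it belongs to $\mathcal K$. Thus $\mathcal K$ is not empty.

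Fix $E\in\mathcal A$. For all large $n$, Lemma~\ref{lem:closure} applies to the convex set $\{m(E,\cdot):m\in C_n\}$, with the bounds from \eqref{eq:Cn}. Letting $n\to\infty$ gives
\begin{equation}\label{eq:K}
\mu(E)\leq\int_Ym(E,y)^q\,d\nu(y)\leq D^p\mu(E),\quad\forall m\in\mathcal K.
\end{equation}

For $t\in\Gamma$, write $m_t(E,y)=m(\Phi^tE,\Psi^ty)$. The map $m\mapsto m_t$ is linear and continuous. Since $Q$ commutes with $U^t$ and $AU^t=V^tA$, we have $(m^{\Part})_t=m^{\Part'}$ with $\Part'=(\Phi^t)^{-1}\Part$. Given $n$, choose $n'$ such that $(\Phi^t)^{-1}\Part_{n'}$ refines $\Part_n$. Then $m\mapsto m_t$ sends $C_{n'}$ into $C_n$. Hence it sends $\mathcal K$ into $\mathcal K$.

\paragraph{Step 3: atoms} Let $m\in\mathcal K$. For disjoint $E,E'\in\mathcal A$, the identity $m(E\cup E',\cdot)=m(E,\cdot)+m(E',\cdot)$ holds on $C_n$ for large $n$, and so it holds for $m$. As $\mathcal A$ is countable, $m(\cdot,y)$ is finitely additive for a.e.\ $y$. By compactness of $X$, it extends to a finite Borel measure. We set this measure to zero for the remaining $y$. Then
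\[ w(x,y)=m(\{x\},y)=\lim_{n\to\infty}m(\Part_n(x),y) \]
is a weight. Let $\mathcal W$ be the set of weights obtained in this way, identified when they agree for a.e.\ $y$. By Step~2, $\mathcal W$ is convex, and together with $w$ it contains $w_t(x,y)=w(\Phi^tx,\Psi^ty)$.

Now sum \eqref{eq:K} over the cells of $\Part_n$ contained in a given $E\in\mathcal A$, and let $n\to\infty$. If $q>1$, we use Lemma~\ref{lem:atoms}(i) and dominated convergence, with the integrable bound $m(X,y)^q$. If $q<1$, we use Lemma~\ref{lem:atoms}(ii) and monotone convergence; taking $E=X$ first shows that $m(\cdot,y)$ is purely atomic for a.e.\ $y$. In both cases,
\begin{equation}\label{eq:W}
\mu(E)\leq\int_Y\sum_{x\in E}w(x,y)^q\,d\nu(y)\leq D^p\mu(E),\quad\forall E\in\mathcal A,\ \forall w\in\mathcal W.
\end{equation}
Moreover, $\sum_xw(x,y)\leq m(X,y)$, with equality when $q<1$. By \eqref{eq:K} with $E=X$, every $w\in\mathcal W$ satisfies Claim~(iii).

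\paragraph{Step 4: an invariant weight} Define
\[ I(w)=\int_Y\sum_xw(x,y)^q\,d\nu(y)\in[1,D^p],\quad w\in\mathcal W. \]
Note that $I(w_t)=I(w)$. Let $I_*$ be the infimum of $I$ on $\mathcal W$ if $q>1$, and the supremum if $q<1$. Since $\mathcal W$ contains midpoints, \eqref{eq:convex} gives
\begin{equation}\label{eq:Cauchy}
c_q\int_Y\sum_x\big(w^{q/2}-w'^{\,q/2}\big)^2\,d\nu\leq\Big|\frac{I(w)+I(w')}{2}-I_*\Big|,\quad\forall w,w'\in\mathcal W.
\end{equation}

Choose $w^{(n)}\in\mathcal W$ with $I(w^{(n)})\to I_*$. Let $R\subseteq X\times Y$ be the union of the sets $\{w^{(n)}_t>0\}$ over all $n$ and $t$. This is an invariant Borel set with countable fibers over $Y$. It carries the invariant measure
\[ \rho(B)=\int_Y\#\{x:(x,y)\in B\}\,d\nu(y). \]
By \eqref{eq:Cauchy}, the sequence $(w^{(n)})^{q/2}$ is Cauchy in $L^2(R,\rho)$. Write its limit as $w^{q/2}$, where $w$ is a weight vanishing outside $R$. Applying \eqref{eq:Cauchy} to the pair $w^{(n)},w^{(n)}_t$ and letting $n\to\infty$ shows that $w_t=w$ $\rho$-a.e. A $\rho$-null set has empty fiber over a.e.\ $y$, and $\Gamma$ is countable, so Claim~(i) holds.

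Next, $(w^{(n)})^q\to w^q$ in $L^1(\rho)$, so $w$ satisfies \eqref{eq:W}. These are inequalities between finite measures on a generating algebra, and they extend to all Borel sets. This proves Claim~(ii).

Finally, pass to a subsequence along which $w^{(n)}\to w$ $\rho$-a.e. If $q>1$, Claim~(iii) follows from Fatou's lemma. If $q<1$, subadditivity of $u\mapsto u^q$ gives
\[ 1\leq\int_Y\Big(\sum_xw^{(n)}\Big)^qd\nu\leq\int_Y\Big(\sum_xw\Big)^qd\nu+\int_R|w^{(n)}-w|^q\,d\rho. \]
The last integrand tends to zero a.e.\ and is bounded by $(w^{(n)})^q+w^q$, which converges in $L^1(\rho)$. Hence the last integral tends to zero. This proves Claim~(iii) and the theorem. \qed

\section{Proofs of Theorems \ref{thm:C0} and \ref{thm:RKHS}}\label{sect:cont}

\paragraph{Proof of Theorem~\ref{thm:C0}} We examine the large atoms of representing measures, as in isomorphic versions of the Banach--Stone theorem \cite{Amir,Cambern}. Rescale so that $\|A^{-1}\|=1$, and put $D=\|A\|$. Define complex measures $m_y$ on $X$ and $n_x$ on $Y$ by
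\[ Af(y)=\int_Xf\,dm_y,\qquad A^{-1}g(x)=\int_Yg\,dn_x. \]
Then $\|m_y\|\leq D$, $\|n_x\|\leq1$, $\Phi_*m_y=m_{\Psi y}$ and $\Psi_*n_x=n_{\Phi x}$.

Apply the identity $f(x)=\int Af\,dn_x$ to $f=\max\{0,1-j\,d(x,\cdot)\}$, and let $j\to\infty$. This shows that $(x,y)\mapsto m_y(\{x\})$ is a pointwise limit of continuous functions, and that
\begin{equation}\label{eq:one}
\int_Ym_y(\{x\})\,dn_x(y)=1,\quad\forall x\in X.
\end{equation}
The set $Z=\{(x,y):|m_y(\{x\})|\geq1\}$ is therefore Borel. It is invariant and has at most $D$ points over each $y$. By \eqref{eq:one} and the bound $\|n_x\|\leq1$, its section over any $x$ has positive $|n_x|$-measure. Let $\pi_x$ be the normalized restriction of $|n_x|$ to this section.

The measure $\int\delta_x\otimes\pi_x\,d\mu(x)$ is invariant, is carried by $Z$, and has first marginal $\mu$. Almost every ergodic component has the same three properties. Choose one, and let $\nu$ be its second marginal. This proves the first assertion. The equality of topological entropies follows from fact (a) of Section~\ref{sect:main}, the variational principle, and symmetry. \qed

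\paragraph{Proof of Theorem~\ref{thm:RKHS}} Let $\mathcal B$ be the set of real continuous functions on $X$ of norm at most 1. The product $\mathcal B^{\num}$ is completely metrizable. For $\mathbf f=(f_j)\in\mathcal B^{\num}$, define the bounded operator
\[ J_{\mathbf f}:\mathcal G\to C^0(X),\qquad J_{\mathbf f}c=\sum_{n,j}c_{n,j}\,f_j\circ\Phi^n. \]
It satisfies $J_{\mathbf f}W=UJ_{\mathbf f}$. We show that $J_{\mathbf f}$ is injective for generic $\mathbf f$.

The functional $c\mapsto\sum c_{n,j}u_{n,j}$ on $\mathcal G$ has squared norm $\sum4^{-|n|-j}|u_{n,j}|^2$. Hence bounded, entrywise convergence of arrays $u$ implies convergence in $\mathcal G^*$. For $j,l\in\num$, let $O_{j,l}$ be the set of $\mathbf f$ for which there is a finite signed measure $\tau$ such that the functional $c\mapsto\int J_{\mathbf f}c\,d\tau-c_{0,j}$ has norm less than $1/l$. This set is open.

To see that it is dense, let $\mathbf f$ satisfy $\|f_j\|\leq1-\eta$, where $\eta>0$ is arbitrarily small. Take a non-periodic point $x$, and points $x_i\neq x$ tending to $x$. Take continuous $b_i:X\to[0,1]$ with $b_i(x)=1$, $b_i(x_i)=0$, and supports shrinking to $\{x\}$. Let $\mathbf f^{(i)}$ be $\mathbf f$ with $f_j$ replaced by $f_j+\eta b_i$, and put $\tau_i=(\delta_x-\delta_{x_i})/\eta$. The numbers $\int f^{(i)}_{j'}\circ\Phi^n\,d\tau_i$ are bounded by $2/\eta$. Since $\Phi^nx\neq x$ for $n\neq0$, they tend to 1 if $(n,j')=(0,j)$ and to 0 otherwise. Thus $\mathbf f^{(i)}\in O_{j,l}$ for large $i$.

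The sequences $\mathbf f$ whose terms are dense in $\mathcal B$ also form a dense $G_\delta$ set. By Baire's theorem, one of them lies in every $O_{j,l}$. For this $\mathbf f$, the equation $J_{\mathbf f}c=0$ implies $c_{0,j}=0$ for all $j$. Since $\ker J_{\mathbf f}$ is invariant under $W^{\pm1}$, it implies $c=0$.

Give $\mathcal H=J_{\mathbf f}\mathcal G$ the norm that makes $J_{\mathbf f}$ unitary. Then $\mathcal H$ is an invariant RKHS with the continuous kernel
\[ k(x,x')=\sum_{n,j}4^{-|n|-j}f_j(\Phi^nx)f_j(\Phi^nx'), \]
and $U|\mathcal H$ is unitarily equivalent to $W$. The space $\mathcal H$ contains every $f_j$, so it is dense in $C^0(X)$. Evaluations at distinct points are then linearly independent on $\mathcal H$, which means that $k$ is strictly positive-definite. \qed

\section{Proof of Theorem \ref{thm:cyclic}}\label{sect:cyclic}

By Sinai's theorem, there are real, two-valued functions $g_0,\ldots,g_r$ of mean 0 and variance 1 such that the variables $U^ng_i$, for $n\in\integer$ and $0\leq i\leq r$, are independent. Indeed, it suffices to take as a factor the product of $r+1$ sufficiently biased coin-tossing processes. Fix $b$ with $|g_i|\leq b$ for all $i$.

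Suppose that the span in the theorem is dense, and let $0<\delta<1$. There are Laurent polynomials $p_{ij}$ such that the errors
\[ e_i=g_i-\sum_{j=1}^rp_{ij}(U)f_j \]
satisfy $\|e_i\|_1\leq\delta^2$. We will derive a contradiction for small $\delta$.

\paragraph{Step 1: eliminating the observables} The matrix $(p_{ij})$ has more rows than columns. Hence there are polynomials $a_0,\ldots,a_r$, not all zero, with $\sum_ia_ip_{ij}=0$ for every $j$. After division by their greatest common divisor, they have no common zero. The functions $\alpha_i=a_i(\sum_l|a_l|^2)^{-1/2}$ are then smooth on the unit circle, and $\sum_i|\alpha_i|^2=1$ there.

A smooth function on the circle has absolutely summable Fourier coefficients, so it can be applied to $U$ on both $L^1$ and $L^2$. On $L^2$, the operator $\alpha_i(U)$ has norm at most 1. From $\sum_ia_i(U)(g_i-e_i)=0$ we get
\begin{equation}\label{eq:G}
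G:=\sum_i\alpha_i(U)g_i=\sum_i\alpha_i(U)e_i.
\end{equation}
For a finitely supported sequence $(c_n)$ we can write $\sum_nc_nU^nG=\sum_{i,n}d_{i,n}U^ng_i$. Here $d$ is absolutely summable, and $\sum|d_{i,n}|^2=\sum|c_n|^2$ by Parseval's identity. Independence and Hoeffding's lemma give
\begin{equation}\label{eq:subG}
\int_X\exp\Big(\Real\sum_nc_nU^nG\Big)\,d\mu\leq\exp\Big(\frac{b^2}{2}\sum_n|c_n|^2\Big).
\end{equation}
The same computation shows that $\|G\|_2=1$.

\paragraph{Step 2: approximation in a factor of small entropy} Round the real and imaginary parts of $e_i$ toward zero to multiples of $\delta$, and call the result $e_i'$. Then $|e_i-e_i'|\leq2\delta$. The real and imaginary parts of $e_i'/\delta$ are integer-valued, with mean absolute value at most $\delta$. By Gibbs' inequality, each has Shannon entropy at most
\[ \eta(\delta)=\sqrt\delta+\log\sum_{n\in\integer}e^{-|n|/\sqrt\delta}, \]
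which tends to zero with $\delta$. The factor $\mathcal F$ generated by $e_0',\ldots,e_r'$ thus has entropy at most $2(r+1)\eta(\delta)$.

The function $G'=\sum_i\alpha_i(U)e_i'$ is $\mathcal F$-measurable, and \eqref{eq:G} gives $\|G-G'\|_2\leq2(r+1)\delta$. For small $\delta$, we can therefore choose an $\mathcal F$-measurable function $v$ with finitely many values such that
\[ \|v\|_2=1,\qquad\Real\int_X\bar v\,G\,d\mu\geq\tfrac12. \]

\paragraph{Step 3: a lower bound for the entropy} Let $H_N$ be the Shannon entropy of the partition generated by $v,Uv,\ldots,U^{N-1}v$. Let $P$ be a cell of positive measure, on which these functions take the values $v_0,\ldots,v_{N-1}$. For $\beta>0$, Jensen's inequality on $P$ and \eqref{eq:subG} give
\[ \frac{\beta}{\mu(P)}\int_P\Real\sum_{n=0}^{N-1}\bar v_n\,U^nG\,d\mu\leq-\log\mu(P)+\frac{\beta^2b^2}{2}\sum_{n=0}^{N-1}|v_n|^2. \]
Multiplying by $\mu(P)$ and summing over the cells, we obtain $\beta N/2\leq H_N+\beta^2b^2N/2$. The choice $\beta=1/(2b^2)$ yields
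\[ \frac{1}{8b^2}\leq\lim_{N\to\infty}\frac{H_N}{N}\leq2(r+1)\eta(\delta). \]
Since $b$ and $r$ do not depend on $\delta$, this is false for small $\delta$. \qed

\section{Examples and discussion}\label{sect:examples}

We consider three examples. The first illustrates Corollary~\ref{cor:entropy}, and the other two show that Theorem~\ref{thm:main} is sharp.

\paragraph{Chaos and noise} Consider the automorphism $(x_1,x_2)\mapsto(2x_1+x_2,x_1+x_2)$ of the 2-torus, its square, and the shift on a sequence of independent standard Gaussian variables. All three have countable Lebesgue spectrum, so their Koopman operators on $L^2$ are unitarily equivalent. Their entropies are $h=\log\frac{3+\sqrt5}{2}$, $2h$ and $\infty$. By Corollary~\ref{cor:entropy}(i), no two of these operators are similar on $L^p$ for any finite $p\neq2$.

Taking the product of each system with a fixed irrational rotation gives mixed-spectrum systems of the kind studied in \cite{DG}. They have identical eigenfrequencies and identical continuous spectra on $L^2$. Yet they are already distinguished by the restrictions of their Koopman operators to $\mathcal D_p^\perp$.

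\paragraph{Symmetric powers} Let $\Phi$ be Chacon's transformation. It is weakly mixing and has minimal self-joinings \cite{dJRS}. That is, in any ergodic joining of finitely many copies of $\Phi$, the coordinates split into independent groups, and within a group they are images of one another under fixed powers of $\Phi$. Let $\Psi$ be the map induced by $\Phi\times\cdots\times\Phi$ on the space $Y$ of unordered $k$-tuples, with the image of the product measure. Define
\[ A1=k^{1/2},\qquad Af(\{x_1,\ldots,x_k\})=\sum_{i=1}^kf(x_i)\quad\text{if }\int_Xf\,d\mu=0. \]
Then $AU=VA$. For $f$ of mean zero, symmetrization and Khintchine's inequality show that $\|Af\|_p$ is comparable to $\|(\sum_i|f(x_i)|^2)^{1/2}\|_p$, with constants depending only on $p$. Comparing the $\ell^2$ and $\ell^p$ norms on $\cmplx^k$, we see that the latter quantity lies between $k^{1/p}\|f\|_p$ and $k^{1/2}\|f\|_p$. The projections onto the constants have norm 1, so $A$ has distortion $D\leq C_pk^{|1/2-1/p|}$.

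Any ergodic joining of $\Phi$ and $\Psi$ lifts to an ergodic joining $(x,x_1,\ldots,x_k)$ of $k+1$ copies of $\Phi$ in which the $x_i$ are independent. Either $x$ is independent of $(x_1,\ldots,x_k)$, or $x=\Phi^nx_i$ for some fixed $n$ and $i$. The conditional distribution of $x$ given the unordered tuple is then non-atomic, or uniform on $k$ points, respectively. The least degree is therefore
\[ k\geq(D/C_p)^{2p/|p-2|}, \]
and the exponent in Theorem~\ref{thm:main} is optimal.

\paragraph{Horocycle flows} Let $\mathsf G=\mathrm{PSL}_2(\real)$. Sunada's construction \cite{Sunada} gives a cocompact lattice $\Lambda_0<\mathsf G$ and finite-index subgroups $\Lambda_1,\Lambda_2$ that are not conjugate in $\mathsf G$, such that the permutation representations of $\Lambda_0$ on $\cmplx^{\Lambda_1\backslash\Lambda_0}$ and $\cmplx^{\Lambda_2\backslash\Lambda_0}$ are equivalent.

A function $f$ on $\Lambda_i\backslash\mathsf G$ corresponds to the $\Lambda_0$-equivariant map $g\mapsto(f(\gamma g))_{\gamma\in\Lambda_i\backslash\Lambda_0}$. Composing this map with the equivalence of representations defines an operator from functions on $\Lambda_1\backslash\mathsf G$ to functions on $\Lambda_2\backslash\mathsf G$. It is bounded and invertible on $C^0$ and on every $L^p$, and it commutes with right translations.

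The two horocycle flows, which are real-analytic and mixing, thus have similar Koopman groups on all of these spaces. They are not isomorphic, since by Ratner's theorem \cite{Ratner} isomorphic horocycle flows have conjugate lattices. Hence the conclusion of Theorem~\ref{thm:main}(ii) cannot be strengthened to isomorphism.

\paragraph{Summary} On $L^2$, and on suitably chosen invariant RKHSs, systems with different entropies can have the same Koopman operator. On $L^p$ with $p\neq2$, the similarity class of the operator determines the system up to mutual virtual factors. It determines the entropy exactly, and it classifies products of Bernoulli and pure point systems.

These results have two limitations. First, our necessary condition for similarity is not sufficient: the irrational rotations by $\alpha$ and $2\alpha$ are virtual factors of each other but have different eigenvalues. Second, the theorems concern exact operators. They identify information that Koopman operators contain, but they do not provide a way of estimating it from a finite time series.

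\end{document}
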